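# The Rolle closure of an o-minimal structure

Claude

*Autonomous unpublished manuscript*

## 1 Introduction

Since Khovanskii's finiteness theorems [K] and Wilkie's work on the real exponential field [W1], o-minimality has become the natural setting for nonarchimedean exponential fields and their convex valuations; see [DMM], [DL] and [KK]. The exponential solves a differential equation, and it is a basic problem to determine for which other equations this theory remains available. For one equation of first order there is a general answer. By Speissegger's theorem on the Pfaffian closure [S], which builds on [W2] and [LR] (see also [KM]), the solutions of a $C^1$ equation $y'=F(t,y)$ can be adjoined to any o-minimal structure that defines $F$. In this paper, we prove such a theorem for systems of equations, and for leaves of arbitrary codimension.

A **structure** will be an expansion of the ordered field $\mathbb R$, and definitions may use parameters. Throughout, $\mathcal S$ is an arbitrary o-minimal structure, and "definable" refers to $\mathcal S$ unless stated otherwise. We write $|\cdot|$ for the maximum norm.

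**Theorem 1** *$\mathcal S$ has an o-minimal expansion $\mathcal S^*$ which defines all of the following functions, whenever it defines the equation in question:*

*a) the solutions on compact intervals of a system $y'=F(t,y)$, where $F$ is continuous on an open subset of $\mathbb R\times\mathbb R^m$ and locally Lipschitz in $y$;*

*b) the restrictions to compact boxes of the solutions of a system $dy=P(x,y)\,dx$, with $x\in\mathbb R^n$ and $y\in\mathbb R^m$, where $P$ either is $C^1$ and satisfies the Frobenius integrability conditions, or is polynomial;*

*c) the restrictions to $[1,\infty)$ of the solutions of $y'=F(t,y)$, where $F$ is continuous on $(0,\infty)\times\mathbb R^m$ and $|F(t,y)-F(t,z)|\le L(t)|y-z|$, with $L$ continuous and $\int_1^\infty L<\infty$;*

*d) the restrictions to $[1,\infty)$ of the solutions of a linear system $y'=A(t)y+b(t)$, continuous on $(0,\infty)$, provided that $y'=Ay$ has a basis of solutions whose directions converge to linearly independent vectors.*

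The Lipschitz condition in a) cannot be relaxed to a Hölder condition. Indeed, the spiral $z=t^{k+i}$, $0\le t\le1$, solves the semialgebraic planar system $z'=(k+i)z(z\bar z)^{-1/(2k)}$. The polynomial case of b) says that the restricted Noetherian functions are compatible with every o-minimal structure. This is false for the restricted analytic functions [LG], and two o-minimal structures need not have a common o-minimal expansion [RSW].

Systems cannot in general be reduced to chains of scalar equations (cf. [F]). The closest earlier results known to us concern certain solutions of analytic systems, treated by quasianalyticity in [RSS], and linear systems of dimension two over an o-minimal structure [LSS].

Theorem 1 rests on an extension of the notion of a Rolle leaf. A **system of $m$ forms** on $U\subset\mathbb R^n$ assigns to each $p\in U$ a linear map $\omega_p:\mathbb R^n\to\mathbb R^m$; we write $\omega=(\omega_1,\dots,\omega_m)$. Paths are piecewise $C^1$. For $\eta>0$, a path $\gamma$ is **$\eta$-transverse** if there is an index $i$ such that

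**(TR)** $\qquad \omega_i(\gamma'(s))>\eta\,|\omega(\gamma'(s))|\qquad$ for all $s$,

for both one-sided derivatives. A set $Z\subset V$ is **$\eta$-separated in $V$** if no $\eta$-transverse path in $V$, closed or not, begins and ends in $Z$.

Let $U$ and $\omega$ be definable, and let $\Gamma$ be a $C^1$-submanifold of $\mathbb R^n$ which is a closed subset of $U$. We call $\Gamma$ a **Rolle leaf** over $\mathcal S$ if:

**(L)** $\quad T_p\Gamma=\ker\omega_p$ for all $p\in\Gamma$, and every path $\gamma$ in $U$ with $\omega(\gamma')=0$ which meets $\Gamma$ lies in $\Gamma$;

**(RO)** $\quad$ for every $\eta>0$, there is a finite cover of $\Gamma$ by definable sets $V\subset U$ such that $\Gamma\cap V$ is $\eta$-separated in $V$.

The Rolle leaves of [S] satisfy this definition with $m=1$ and $V=U$. Hence the following result contains the o-minimality of the Pfaffian closure.

**Theorem 2** *The expansion $\mathcal S'$ of $\mathcal S$ by all Rolle leaves over $\mathcal S$, of all codimensions, is o-minimal.*

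We iterate this operation transfinitely, taking unions at limit stages. The result is an o-minimal structure $\mathcal S^*$ which defines all Rolle leaves over itself. We call it the **Rolle closure** of $\mathcal S$. It is the structure of Theorem 1.

The main new ingredient is the following finiteness theorem. It assumes no integrability.

**Theorem 3** *For every $m\ge 0$ there is $\eta_m>0$ with the following property. Let $(Y_a,\omega_a)$ be a definable family of $C^1$-submanifolds of $\mathbb R^n$ with systems of $m$ forms, such that $\omega_a$ is injective on every tangent space of $Y_a$. Then there is $N\in\mathbb N$ such that, for all $a$, every $\eta_m$-separated subset of $Y_a$ has at most $N$ elements.*

Khovanskii's argument removes one form at a time, and it needs the exact signs of certain Jacobians. For systems this breaks down, since the differentials of the first integrals are known only approximately. Only minors which are far from zero can be used, and these vary from point to point. We patch the local choices together by a vanishing theorem for matroid complexes. This is done in Sections 2 and 3. Theorem 2 is deduced in Sections 4 and 5, and Theorem 1 in Section 6.

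Finally, we return to valuations. The **principal exponential rank** of an exponential field was introduced by F.-V. and S. Kuhlmann [KK]. It can be identified with the ordered set of classes of positive infinite elements, where two elements are equivalent if each is bounded by an iterated exponential of the other. In Section 7 we show that their theory applies to the Rolle closure of $\mathbb R_{\rm an}$, which expands $\mathbb R_{\rm an,exp}$. More generally:

**Theorem 4** *If $\mathcal S$ is polynomially bounded, then $\mathcal S^*$ is exponentially bounded. The principal exponential rank of its Hardy field is a singleton. In the models of $T={\rm Th}(\mathcal S^*)$, the $T$-convex valuation rings are the convex subrings closed under $\exp$, and every order type occurs as the principal exponential rank of such a model.*

For the Pfaffian closure, exponential boundedness is due to Lion, Miller and Speissegger [LMS].

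We use the basic theory of o-minimal structures [D1] freely. Members of a definable family are always decomposed uniformly, that is, into finitely many definable families of cells. A $C^r$-cell of dimension $e$ is definably $C^r$-diffeomorphic to $\mathbb R^e$, uniformly in families. In particular, every definable set $X$ is an increasing union of a definable family of compact sets $X_r$, again uniformly in families.

## 2 Complexes of sign vectors

Let $\mathbf O$ be the complex of free abelian groups with generators $[+],[-]$ in degree $0$ and $[0]$ in degree $1$, where $d[\pm]=\pm[0]$. Its cohomology is $\mathbb Z$, generated by $\mathbf 1:=[+]+[-]$.

The tensor power $\mathbf O^s$ has as a basis the **sign vectors** $\alpha\in\{+,0,-\}^s$. The degree of $\alpha$ is the cardinality of its **zero set** $z(\alpha):=\{k\mid\alpha_k=0\}$. If $\alpha^{(k)}$ denotes $\alpha$ with its $k$-th entry replaced by $0$, then

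$$d\alpha=\sum_{k\notin z(\alpha)}(-1)^{\#\{l\in z(\alpha)\,\mid\, l<k\}}\,\alpha_k\,\alpha^{(k)}.\tag{1}$$

A tuple $h=(h_1,\dots,h_s)$ of $C^1$-functions on $\mathbb R^m$ is **in general position** if, at every point, the differentials of those $h_k$ which vanish there are linearly independent. Then

$$S_\alpha:=\{x\mid \operatorname{sign}h(x)=\alpha\}$$

is empty or a manifold of codimension $\deg\alpha$, and $S_{\alpha^{(k)}}$ lies in its closure. Suppose that $h$ and a further function $g$ are $C^m$. By Sard's theorem, $(h,g-c)$ is then in general position for almost all constants $c$.

Assume that $\{h_1\ge0\}$ is compact. For $\alpha$ of degree $m$ with $\alpha_1\ne-$, the set $S_\alpha$ is finite. We define

$$\langle\alpha\rangle:=\sum_{x\in S_\alpha}\operatorname{sign}\det dh_{z(\alpha)}(x),$$

taking the rows in increasing order, and we extend this linearly.

**Lemma 5** *If $\beta$ has degree $m-1$ and $\beta_1\neq-$, then $\langle d\beta\rangle=0$.*

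Proof: The closure of $S_\beta$ is a compact $1$-manifold with boundary. Orient it so that a $1$-form $\lambda$ is positive on it if and only if $\det(\lambda,dh_{z(\beta)})>0$. Its boundary is the union of the sets $S_{\beta^{(k)}}$. A point of $S_{\beta^{(k)}}$ is an initial point if and only if $\beta_k\det(dh_k,dh_{z(\beta)})>0$. So by (1), $\langle d\beta\rangle$ is the number of initial points minus the number of terminal points. □

Let $\Pi\subset\mathbb R^m$ be a linear subspace. A set $J\subset\{1,\dots,m\}$ is **good** for $\Pi$ if the projection $\zeta\mapsto\zeta_J$ is injective on $\Pi$. It is **$\theta$-good** if $|\zeta_J|\ge\theta|\zeta|$ for all $\zeta\in\Pi$. The sign vectors with good zero set span a subcomplex $\mathbf B(\Pi)$ of $\mathbf B:=\mathbf O^m$. The next lemma is a form of the well-known vanishing theorem for matroid complexes (cf. [B]).

**Lemma 6** *$H^q(\mathbf B(\Pi))=0$ for all $q>\dim\Pi$.*

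Proof: We use induction on $m$, the case $m=0$ being trivial. Set $\Pi':=\Pi\cap\{\zeta_m=0\}\subset\mathbb R^{m-1}$. If $\Pi'=\Pi$, then $\mathbf B(\Pi)=\mathbf B(\Pi')\otimes\mathbf O$ has the same cohomology as $\mathbf B(\Pi')$.

Otherwise, $\dim\Pi'=\dim\Pi-1$. The sign vectors ending in $0$ span the subcomplex $\mathbf B(\Pi')\otimes[0]$, which has no cohomology above $\dim\Pi$. If the projection $\Pi\to\mathbb R^{m-1}$ is not injective, the quotient complex is zero. If it is injective with image $\Pi''$, the quotient consists of two copies of $\mathbf B(\Pi'')$. The long exact sequence now gives the assertion. □

**Lemma 7** *Given $j\le m$ and $\theta>0$, there are $\theta'>0$ and a finite open cover of the Grassmannian of $j$-planes in $\mathbb R^m$ such that each member $O$ of the cover contains a plane $\Pi_O$ with the following properties:*

*a) a set which is $\theta$-good for some plane in $O$ is good for $\Pi_O$;*

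*b) a set which is good for $\Pi_O$ is $\theta'$-good for all planes in $O$.*

Proof: The case $j=0$ is trivial. For $j>0$ and each $J$, the minimum of $|\zeta_J|$ over the unit vectors $\zeta\in\Pi$ depends continuously on $\Pi$. It is positive precisely if $J$ is good. So every plane has a neighborhood satisfying a) and b) for some $\theta'$. Now use compactness. □

## 3 A Rolle theorem for systems of forms

In this section we prove Theorem 3, by induction on $m$. For $m=0$, the sets $Y_a$ are finite of bounded size, and we set $\eta_0:=1$.

Let $m\ge1$ and $\theta_0:=1$. For $k=1,\dots,m$, let $\theta_k$ be the constant $\theta'$ which Lemma 7 gives for $j=m-k$ and $\theta=\theta_{k-1}$, and fix the corresponding cover. Choose $\eta=\eta_m\in(0,\frac14)$ such that

$$m\eta\le\eta_{m-k}\quad\text{and}\quad 2\eta\le\theta_k\,\eta_{m-k}\qquad(1\le k\le m).\tag{2}$$

- **Reduction to $\mathbb R^m$.**

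We decompose $Y_a$ into $C^{2m+1}$-cells on which $\omega_a$ is $C^{2m+1}$, and treat the cells separately.

Take a cell of dimension $j<m$. At each of its points, choose a set $J$ of $j$ indices for which the minor $\omega_J$ on the tangent space has maximal absolute value. By Cramer's rule, $|\omega(\xi)|\le m|\omega_J(\xi)|$ for all tangent vectors $\xi$. Decompose further so that $J$ is constant. By (2), a set which is $\eta$-separated for $\omega$ is then $\eta_j$-separated for $\omega_J$, and the induction hypothesis applies.

A cell of dimension $m$ can be identified with $\mathbb R^m$. So we may assume that $Y_a=\mathbb R^m$ and that $\omega=\omega_a$ is a $C^{2m}$-map into ${\rm GL}_m(\mathbb R)$. Let $Z$ be a finite $\eta$-separated set. It suffices to bound its size independently of $a$.

Set $h_1(x):=\rho-\sum x_i^2$, with $\rho>0$ so large that $Z$ lies in the interior of the ball $K:=\{h_1\ge0\}$.

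- **A substitute for first integrals.**

**Lemma 8** *There is a smooth map $\varphi:\mathbb R^m\to[-1,1]^m$ with the following properties.*

*a) If $x\in K$ and $\omega_i(\xi)>2\eta|\omega(\xi)|$ at $x$, then $d\varphi_i(x)\xi\ge0$. The inequality is strict if $|\varphi_i(x)|<1$.*

*b) For each $c\in(-1,1)^m$, the equation $\varphi=c$ has at least $\#Z$ solutions in the interior of $K$. At all its solutions in $K$, $\det d\varphi$ has the same nonzero sign.*

Proof: Let $F_i$ be the set of end points of the paths which begin in $Z$ and satisfy (TR) with the index $i$. This set is open, since (TR) survives small $C^1$-perturbations. Set $u_i:=1$ on $F_i$ and $u_i:=-1$ elsewhere. Then $u_i$ is nondecreasing along every path satisfying (TR) with the index $i$. Let $\varphi_i$ be the convolution of $u_i$ with a smooth probability density which is positive exactly on the open $\varepsilon$-ball about $0$.

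a): Take $\varepsilon$ so small that $\omega_{x'}\omega_x^{-1}$ is within $\eta/2$ of the identity whenever $x\in K$ and $|x'-x|\le2\varepsilon$. Then every $\xi$ in the open cone

$$C:=\{\xi\mid\omega_i(\xi)>2\eta|\omega(\xi)|\text{ at }x\}$$

satisfies $\omega_i(\xi)>\eta|\omega(\xi)|$ at all these points $x'$. Hence the distribution $\partial_\xi u_i$ is a nonnegative measure on the open $2\varepsilon$-ball about $x$, and $d\varphi_i(x)\xi\ge0$.

Suppose that equality holds for some $\xi\in C$. The linear form $d\varphi_i(x)$ is nonnegative on the open set $C$, so it is zero. Therefore, all measures $\partial_\xi u_i$ with $\xi\in C$ vanish on the open $\varepsilon$-ball about $x$. As $C$ spans $\mathbb R^m$, the function $u_i$ is almost everywhere constant on this ball. Thus $|\varphi_i(x)|=1$.

b): For small $r$, the parallelepipeds $Q_z:=\{x\mid|\omega_z(x-z)|\le r\}$, $z\in Z$, are disjoint and lie in the interior of $K$. Take $x$ near the face on which the $i$-th coordinate of $\omega_z(x-z)$ is $r$. If $r$ is small, the segment from $z$ to $x$ satisfies (TR) with the index $i$, so $u_i(x)=1$. If $x$ is near the opposite face, the same holds for the segment from $x$ to $z$. Then $u_i(x)=-1$, because $Z$ is $\eta$-separated.

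For small $\varepsilon$, we thus have $\varphi_i=\pm1$ on these two faces. By the Poincaré–Miranda theorem, $\varphi=c$ has a solution in every $Q_z$.

At any solution in $K$, let $(\ell_1,\dots,\ell_m)$ be the $i$-th row of $d\varphi\circ\omega^{-1}$. Apply a) to the vector $\xi$ with $\omega_i(\xi)=\frac12$ and $\omega_l(\xi)=-\operatorname{sign}\ell_l$ for $l\ne i$. This gives $\ell_i/2>\sum_{l\ne i}|\ell_l|$. So the matrix is strictly diagonally dominant with positive diagonal, and its determinant is positive. Since $\det\omega$ has constant sign, the assertion follows. □

- **Construction of a cocycle.**

We shall extend $h_1$ in $m$ steps to a tuple $h=(h_1,\dots,h_s)$ in general position. For such a tuple, let $\mathbf A$ be the subcomplex of $\mathbf O^s$ spanned by the $\alpha$ with $\alpha_1\ne-$, modulo the subcomplex spanned by those with $S_\alpha=\emptyset$. Note that $\mathbf A^{q}=0$ for $q>m$. Whenever a function is added to $h$, we carry along all previous data by the chain map $\alpha\mapsto\alpha\otimes\mathbf 1$.

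The differential of $\mathbf A\otimes\mathbf B$ is $d'+d''$, where

$$d'(\alpha\otimes\beta)=d\alpha\otimes\beta,\qquad d''(\alpha\otimes\beta)=(-1)^{\deg\alpha}\alpha\otimes d\beta .$$

An element of $\mathbf A\otimes\mathbf B$ will be called **$\theta$-admissible** if, for each $\alpha\otimes\beta$ occurring in it, $z(\beta)$ is $\theta$-good for all planes $\omega(T_xS_\alpha)$, $x\in S_\alpha$. Adding functions to $h$ preserves this property. So does $d'$, because every tangent space of $S_{\alpha^{(k)}}$ is contained in a limit of tangent spaces of $S_\alpha$.

We construct $\theta_k$-admissible elements $w_k\in\mathbf A^k\otimes\mathbf B^{m-k}$ such that

$$d''w_0=0\qquad\text{and}\qquad d'w_{k-1}+d''w_k=0\quad(1\le k\le m).\tag{3}$$

We begin with $h=(h_1)$ and $w_0:=[+]\otimes(0,\dots,0)$.

Suppose that $w_{k-1}$ has been constructed. For every set $A$ of $k$ indices of the present tuple $h$, and every $J\subset\{1,\dots,m\}$ with $m-k$ elements, set

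$$P_{A,J}:=\det(dh_A,\omega_J),\qquad p_{A,J}:=P_{A,J}\Big(\sum_{J'}P_{A,J'}^2+\sum_{l\in A}h_l^2\Big)^{-1/2}.$$

By general position, these functions are defined on all of $\mathbb R^m$. On the manifold $\{h_A=0\}$, the vector $(p_{A,J})_J$ is a unit Plücker vector of the image under $\omega$ of the tangent space.

Pull our cover of the Grassmannian back to the compact set of unit Plücker vectors, and let $\delta$ be a Lebesgue number for it. For each pair $A,J$, add to $h$ a fixed number of functions $p_{A,J}-c$, where the constants $c$ cut $[-1,1]$ into intervals shorter than $\delta$. Each step costs at most one derivative, so all functions are $C^m$. We can therefore choose the constants so as to keep general position.

Now write $d'w_{k-1}=\sum_\alpha\alpha\otimes y_\alpha$ with $y_\alpha\in\mathbf B^{m-k+1}$. The previous equations in (3) give $d''d'w_{k-1}=-d'd''w_{k-1}=0$. Thus each $y_\alpha$ is a cocycle.

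If $y_\alpha\ne0$, then $z(\alpha)$ is one of the sets $A$ above. The new functions have constant signs on $S_\alpha$. So all planes $\omega(T_xS_\alpha)$ lie in a single member $O$ of the cover. By admissibility and Lemma 7 a), $y_\alpha\in\mathbf B(\Pi_O)$. Since $\dim\Pi_O=m-k$, Lemma 6 yields $v_\alpha\in\mathbf B(\Pi_O)$ of degree $m-k$ with $dv_\alpha=y_\alpha$. Then

$$w_k:=(-1)^{k+1}\sum_\alpha\alpha\otimes v_\alpha$$

satisfies (3), and it is $\theta_k$-admissible by Lemma 7 b).

In the last step, $\Pi_O=0$ and $\mathbf B(\Pi_O)=\mathbf B$. There we subtract from $v_\alpha$ a multiple of $\mathbf 1^{\otimes m}$, so that $(+,\dots,+)$ does not occur in it. The remaining sign vectors span a subcomplex $\mathbf B_0$ with $\mathbf B=\mathbf B_0\oplus\mathbb Z\mathbf 1^{\otimes m}$. Hence $\mathbf B_0$ is acyclic, and so is $\mathbf A\otimes\mathbf B_0$, as the complexes are free. By (3) and since $\mathbf A^{m+1}=0$, the sum of the $w_k$ is a cocycle of $\mathbf A\otimes\mathbf B_0$. We conclude:

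$$w_0+\dots+w_m\ \text{ is a coboundary.}\tag{4}$$

The number of functions in $h$ depends only on $m$. There are only finitely many complexes $\mathbf B(\Pi)$. If we fix in advance a primitive for each of their coboundaries, then the coefficients of the $w_k$ are bounded in terms of $m$. Finally, the manifolds $S_\alpha$ belong to definable families which depend only on the given family. Their parameters are $a$, $\rho$ and the constants $c$.

- **Counting.**

Choose $c\in(-1,1)^m$ such that $(h,\varphi-c)$ is in general position, and form $\langle\cdot\rangle$ for this tuple. It is well defined on the part of degree $m$ of $\mathbf A\otimes\mathbf B$. The number $\langle w_0\rangle$ counts, with signs, the solutions of $\varphi=c$ in the interior of $K$. By Lemma 8 b), Lemma 5 and (4),

$$\#Z\ \le\ |\langle w_0\rangle|\ \le\ \sum_{k=1}^m|\langle w_k\rangle| .\tag{5}$$

Let $\alpha\otimes\beta$ occur in $w_k$ with $k\ge1$, and set $J:=z(\beta)$. Then $\omega_J$ is a system of $m-k$ forms which is injective on the tangent spaces of $S_\alpha\subset K$. Further, $|\langle\alpha\otimes\beta\rangle|$ is at most the cardinality of

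$$Z':=\{x\in S_\alpha\mid\varphi_J(x)=c_J\}.$$

Let $\gamma$ be a path in $S_\alpha$ which begins in $Z'$ and is $\eta_{m-k}$-transverse for $\omega_J$, with the index $i\in J$. By admissibility and (2),

$$\omega_i(\gamma')>\eta_{m-k}|\omega_J(\gamma')|\ge\eta_{m-k}\theta_k|\omega(\gamma')|\ge2\eta|\omega(\gamma')| .$$

By Lemma 8 a), $\varphi_i\circ\gamma$ is nondecreasing and has positive initial derivative. So $\gamma$ does not end in $Z'$. That is, $Z'$ is $\eta_{m-k}$-separated in $S_\alpha$.

The induction hypothesis now bounds $\#Z'$, and hence the right-hand side of (5), independently of $a$ and $Z$. This proves Theorem 3. □

## 4 Intersecting Rolle leaves with definable sets

With Theorem 3 at hand, we can follow the usual course of Khovanskii theory (cf. [K], [MR], [S]). Let $\Gamma$ be a Rolle leaf for $(U,\omega)$.

A $C^2$-cell $Y\subset U$ is **regular** if $\omega$ is $C^1$ on $Y$ and

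$$E_Y(p):=T_pY\cap\ker\omega_p$$

has constant dimension. Every definable family of subsets of $U$ can be decomposed into regular cells. We can also require that a given definable map be $C^1$ on each cell, with differential of constant rank on $E_Y$. This follows by induction on dimension, since these conditions hold locally on a cell outside a subset of smaller dimension.

**Lemma 9** *If $Y$ is regular, then $Y\cap\Gamma$ is a closed $C^1$-submanifold of $Y$ with tangent spaces $E_Y(p)$.*

Proof: Let $d:=\dim E_Y$ and $p\in Y\cap\Gamma$. Near $p$, the leaf is the zero set of a $C^1$-submersion. The differential at $p$ of its restriction to $Y$ has kernel $E_Y(p)$. So near $p$, the set $Y\cap\Gamma$ lies in a $d$-dimensional submanifold $M$ with $T_pM=E_Y(p)$.

On the other hand, compose the flows of a local frame of $E_Y$, starting at $p$. This gives an immersion of a small $d$-ball into $Y$, whose image lies in $\Gamma$ by (L). This image is a neighborhood of $p$ in $M$. □

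**Lemma 10** *For every definable family $(X_a)$, the number of connected components of $X_a\cap\Gamma$ is bounded independently of $a$.*

Proof: We use induction on $e:=\max\dim X_a$. We may assume that each $X_a$ is a regular cell $Y$ of dimension $e$, with $d=\dim E_Y$ independent of $a$.

If $d=0$, take the cover given by (RO) for $\eta_m$. Theorem 3, applied to $C^1$-cells which decompose the sets $Y\cap V$, bounds the cardinality of $Y\cap\Gamma$.

If $d>0$, identify $Y$ with $\mathbb R^e$ and set $\Sigma_c:=\{p\mid p-c\perp E_Y(p)\}$ for $c\in\mathbb R^e$. The set of all $(p,c)$ with $p\in\Sigma_c$ has dimension $2e-d$. So we can choose $c$, definably in $a$, such that $\dim\Sigma_c<e$. By Lemma 9, every component of $Y\cap\Gamma$ has a point nearest to $c$, and this point lies in $\Sigma_c$. Apply the induction hypothesis to $\Sigma_c$. □

We note that a product of Rolle leaves is a Rolle leaf for the combined system of forms. Indeed, a path satisfying (TR) projects to a path satisfying (TR) in the factor to which its index belongs. Also, $\mathbb R^n$ is a Rolle leaf for the empty system.

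## 5 Passing to Hausdorff limits

We obtain complements by the method of limit sets, which is due to Charbonnel [C], Wilkie [W2], Lion and Rolin [LR] and Speissegger [S]. We give the full argument in the form needed here.

- **Limit sets.**

A **basic family** $\mathcal A$ is a family of compact sets $A_a=g(X_a\cap\Gamma)$. Here $\Gamma\subset U\subset\mathbb R^N$ is a Rolle leaf, $(X_a)$ is a definable family of compact subsets of $U$, and $g:\mathbb R^N\to\mathbb R^n$ is a definable $C^1$-map.

Let $\overline{\mathcal A}$ be the closure of $\mathcal A$ in the space of compact subsets of $\mathbb R^n$ with the Hausdorff metric, in which $\emptyset$ is isolated. Its members are called **limit sets**. Products of limit sets are limit sets. We denote by $\mathcal D$ the class of all sets

$$S[C]:=\{x\mid (p,x)\in S\text{ for some }p\in C\},$$

where $C$ is a limit set and $S$ is definable. This class contains the definable sets. It is closed under finite unions, intersections and products, and under images and preimages by definable maps.

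It also contains every Rolle leaf $\Gamma$. To see this, let $\tau:\mathbb R^N\to(-1,1)^N$ be a semialgebraic diffeomorphism, and let $(U_r)$ exhaust $U$ by compact sets. The closure $C$ of $\tau(\Gamma)$ is the limit of the sets $\tau(U_r\cap\Gamma)$, and $\Gamma=U\cap\tau^{-1}(C)$.

**Lemma 11** *Let $C$ be a limit set and $(S_b)$ a definable family. There is a basic family $\mathcal A$ such that every $S_b[C]$ is the union of an increasing sequence from $\overline{\mathcal A}$. Consequently, the fibers of a set in $\mathcal D$ have a bounded number of components, and the closure of a bounded set in $\mathcal D$ lies in $\mathcal D$.*

Proof: Write $C=\lim C_{a_k}$ with $C_a=g(X_a\cap\Gamma)$, and let $\varepsilon_k$ be the distance from $C_{a_k}$ to $C$. Let $(S_{b,r})$ exhaust $S_b$ by compact sets. The sets

$$\{x\mid \operatorname{dist}((g(q),x),S_{b,r})\le\varepsilon\ \text{ for some }q\in X_a\cap\Gamma\}$$

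form a basic family $\mathcal A$ with parameters $a,b,r,\varepsilon$, for the leaf $\Gamma\times\mathbb R^n$. For $(a,\varepsilon)=(a_k,\varepsilon_k)$, they converge to $S_{b,r}[C]$. This proves the first assertion.

The bound of Lemma 10 passes to Hausdorff limits and to increasing unions. Finally, a bounded increasing sequence of compact sets converges to the closure of its union. □

- **Boundaries.**

The following estimate is of a type going back to Vitushkin (cf. [YC]).

**Lemma 12** *Let $A$ be a null subset of a cube $Q\subset\mathbb R^n$, $n\geq 1$. Suppose that $A$ meets every affine subspace parallel to a coordinate subspace in at most $N$ components. Then for $0<r\le1$, it can be covered by at most $\kappa r^{1-n}$ closed cubes of side $r$, where $\kappa$ depends only on $Q$ and $N$.*

Proof: Choose a grid of mesh $r$ with no vertex in $A$. In each closed grid cube meeting $A$, take a face of least dimension $k$ which meets $A$. Then $k\ge1$, and $A$ misses the relative boundary of this face. So the face contains a component of the intersection of $A$ with its affine span. Thus each $k$-plane of the grid contains at most $N$ such faces. There are $O(r^{k-n})$ such planes meeting $Q$, and each face lies in at most $2^n$ cubes. □

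**Lemma 13** *The boundary of a bounded set $A\subset\mathbb R^n$ in $\mathcal D$ is contained in a nowhere dense limit set $B$. Moreover, $B$ can be chosen as a Hausdorff limit of uniformly bounded sets*

$$B_a=\operatorname{cl}\,g(X'_a\cap\Gamma),\tag{6}$$

*where $(X'_a)$ is a definable family, decomposed into regular cells $Y$ such that $dg$ has constant rank less than $n$ on $E_Y$.*

Proof: By Lemma 11, $A$ is the union of an increasing sequence from $\overline{\mathcal A}$, for a basic family $A_a=g(X_a\cap\Gamma)$. We may assume that all $A_a$ lie in one cube. Decompose $X_a$ into regular cells on which $dg|E_Y$ has constant rank. Let $X'_a$ be the union of the cells where this rank is less than $n$. On the other cells, $g|Y\cap\Gamma$ is an open map by Lemma 9. As $A_a$ is closed, its boundary lies in $B_a$.

Let $\mathcal B$ be the closure of $\{B_a\}$ in the Hausdorff metric. It is compact. Exhausting $X'_a$ by compact sets, we see that its members are limit sets. The set $g(X_a'\cap\Gamma)$ is null by the rank theorem. By Lemma 10, it satisfies Lemma 12 with a constant independent of $a$. This estimate passes to closures and to Hausdorff limits. Hence all members of $\mathcal B$ are nowhere dense.

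Now let a set $A'$ be the Hausdorff limit, or the increasing union, of compact sets $A_k$ whose boundaries lie in sets $B_k\in\mathcal B$. After passing to a subsequence, the $B_k$ converge to some $B\in\mathcal B$. Any ball about a boundary point of $A'$ meets both $A_k$ and its complement for large $k$, and so it meets $B_k$. Thus the boundary of $A'$ lies in $B$. Apply this first to the members of $\overline{\mathcal A}$, and then to $A$. □

- **Complements.**

Set $I:=[-1,1]$. We call a subset of $\mathbb R^n$ **flat** if some projection omitting one coordinate maps it homeomorphically onto its image.

**Lemma 14** *Given finitely many subsets of $I^n$ in $\mathcal D$, there is a finite partition of $I^n$, compatible with them, into connected sets in $\mathcal D$ which are open or flat.*

Proof: We use induction on $n$, the case $n=0$ being trivial. Every flat subset of $I^n$ in $\mathcal D$ has a partition of the required kind: project it to $I^{n-1}$, apply the induction hypothesis, and pull back.

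By Lemma 13, there is a compact nowhere dense set $B\subset I^n$ in $\mathcal D$ which contains the boundaries of $I^n$ and of the given sets. The sets

$$D_l:=\{x\in I^{n-1}\mid\#B_x\ge l\}$$

lie in $\mathcal D$. Let $N$ bound the number of components of the fibers $B_x$. For $x\in D_{N+1}$, the fiber contains an interval with rational end points. So $D_{N+1}$ has no interior, by Baire's theorem.

Take a partition of $I^{n-1}$ compatible with $D_1,\dots,D_{N+1}$. Over an open piece $O$, the set $B$ consists of the graphs of functions $-1=f_1<\dots<f_l=1$, and these graphs lie in $\mathcal D$. The function $f_i$ is discontinuous at $x$ precisely if the closure of its graph contains a point $(x,y)$ with $y\ne f_i(x)$. So the set $\Delta\subset O$ of all discontinuities lies in $\mathcal D$.

Let $O_\nu\subset O$ be the set where all gaps $f_{i+1}-f_i$ are at least $1/\nu$. Since $B$ is compact and has exactly $l$ points over each point of $O$, the set $O_\nu$ is closed in $O$, and the restrictions of the $f_i$ to it are continuous. By Baire's theorem, $\Delta$ has no interior.

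Refine the partition so that it is also compatible with these sets $\Delta$. Over a flat piece $S$, the cylinder $S\times I$ is flat. Over an open piece, the $f_i$ are now continuous. The cylinder then consists of their graphs, which are flat, and of the bands between them. These bands lie in $\mathcal D$. They are open and connected and they miss $B$, so they are compatible with the given sets. □

**Proof of Theorem 2:** Lemma 14 and the maps $\tau$ show that $\mathcal D$ is closed under complements. Hence it contains all sets definable in $\mathcal S'$. By Lemma 11, its subsets of $\mathbb R$ have finitely many components. □

## 6 Solutions of differential equations

In this section, "definable" refers to $\mathcal S^*$. Consider a definable system $dy=P(x,y)\,dx$, where $P$ is continuous on an open set $\Omega\subset\mathbb R^n\times\mathbb R^m$ and locally Lipschitz in $y$. Set

$$\omega:=dy-P(x,y)\,dx .$$

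Let $f$ be a solution on an open box $Q$. Its graph $\Gamma$ is closed in $U:=\Omega\cap(Q\times\mathbb R^m)$, and it satisfies (L) by Gronwall's inequality. To show that $f$ is definable, it suffices to verify (RO).

**Lemma 15** *Let $\mathcal G$ be a set of solutions on an open box $Q_1$, whose graphs cover a set $V$. Assume that the difference $\Delta$ of any two of them satisfies*

$$|\Delta(x')-\Delta(x)|\le\eta|\Delta(x)|\qquad\text{for all }x,x'\in Q_1 .\tag{7}$$

*Then no $\eta$-transverse path in $V$ begins and ends on the graph of the same member of $\mathcal G$.*

Proof: Let $\gamma(s)=(x(s),y(s))$ be a path in $V$ satisfying (TR) with the index $i$. By (7), exactly one $g_s\in\mathcal G$ passes through $\gamma(s)$. For $\Delta=g_{s+r}-g_s$ we have

$$\Delta(x(s+r))=y(s+r)-g_s(x(s+r))=r\,\omega(\gamma'(s))+o(r),$$

with the appropriate one-sided derivative. Fix $x_0\in Q_1$ and let $\psi(s)$ be the $i$-th coordinate of $g_s(x_0)$. By (7), $\psi$ is continuous, and for small $r>0$,

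$$\psi(s+r)-\psi(s)\ \ge\ r\big(\omega_i(\gamma'(s))-\eta|\omega(\gamma'(s))|\big)+o(r)\ >\ 0 .$$

So $\psi$ is strictly increasing. □

**Proof of Theorem 1:** a) and b): We may assume that $Q$ is bounded and that $f$ is a solution on a neighborhood of its closure. We claim that the graph of $f$ lies in a definable set $W$ through each point of which passes a solution, on a box of locally uniform size. In a), and in the integrable case of b), we take $W=\Omega$, by the theorems of Picard–Lindelöf and Frobenius.

Let $P$ be polynomial. For $p=(x^0,y^0)$, let $g_p(x)$ be obtained by solving the equation along the segment from $x^0$ to $x$, with initial value $y^0$. This function is analytic on a box about $x^0$ of locally uniform size. The Taylor coefficients at $x^0$ of $dg_p-P(x,g_p)\,dx$ are polynomials in $p$. Their common zero set $W$ is algebraic. It contains the graph of $f$, because there $g_p=f$ near $x^0$. This proves the claim.

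Now fix $\eta>0$. Each point of the graph has a box neighborhood $Q_1\times Q_2$ such that the solutions through the points of $V:=W\cap(Q_1\times Q_2)$ are defined on $Q_1$ and stay in a fixed box on which $P$ is Lipschitz in $y$. If $Q_1$ is small enough, Gronwall's inequality gives (7). Finitely many of these sets $V$ cover the compact closure of $\Gamma$. By Lemma 15, their intersections with $U$ witness (RO).

c): Take $Q=(1,\infty)$. Choose $t_0>1$ such that $\exp(\int_{t_0}^\infty L)\le1+\eta$. All solutions exist on $(t_0,\infty)$ and satisfy (7) there. So Lemma 15 applies to $V=(t_0,\infty)\times\mathbb R^m$. The rest of $\Gamma$ is covered as in a).

d): After a constant linear change of coordinates, the homogeneous system has a fundamental matrix $\Phi=G(t)D(t)$, where $G(t)$ tends to the identity and $D(t)$ is diagonal with positive diagonal entries. The map $\varphi(t,y):=\Phi(t)^{-1}(y-f(t))$ vanishes on $\Gamma$ and satisfies

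$$d\varphi=D^{-1}G^{-1}\omega .$$

Choose $t_0>1$ such that $G(t)^{-1}$ is within $\eta$ of the identity for $t>t_0$. Along a path in $V=(t_0,\infty)\times\mathbb R^m$ satisfying (TR) with the index $i$, the function $\varphi_i$ is strictly increasing. So $\Gamma\cap V$ is $\eta$-separated in $V$. Again, the rest of $\Gamma$ is covered as in a). □

Note that we adjoin individual solutions. The theorem makes no assertion about their dependence on initial values.

## 7 The exponential rank of the Rolle closure

As in [LMS], we bound the growth of definable functions by showing that they satisfy differential equations over $\mathcal S$.

Let $\mathcal S_1$ be an o-minimal expansion of $\mathcal S$. A tuple $x$ in an elementary extension of $\mathcal S_1$ is **generic** if it lies in no $\mathcal S_1$-definable set with empty interior. An $\mathcal S_1$-definable map $F$ has derivatives of all orders at such a point. Let $J(F,x)$ consist of the coordinates of $x$ and of all $\partial^\alpha F(x)$.

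We call $\mathcal S_1$ **differentially algebraic** over $\mathcal S$ if all these sets $J(F,x)$ have finite rank with respect to definable closure in $\mathcal S$. We write $j^kF(x)$ for the tuple $(x,(\partial^\alpha F(x))_{|\alpha|\le k})$.

**Lemma 16** *$\mathcal S'$ is differentially algebraic over $\mathcal S$.*

Proof: Let $F$ be an $\mathcal S'$-definable function on an open subset of $\mathbb R^n$. Using the maps $\tau$, we may assume that its graph is bounded. The graph has no interior. So by Lemma 13, it lies in a limit $B=\lim B_{a_l}$ of sets (6) in $\mathbb R^{n+1}$. Let $e$ be the number of coordinates of a pair $(a,q)$ with $q\in X'_a$. Let $g_0$ consist of the first $n$ components of $g$.

*Claim. For each $k$ there is a closed $\mathcal S$-definable set $M_k$ of dimension at most $e$ which contains the $k$-jets of all $\mathcal S'$-definable $C^k$-functions $H$ on open boxes with graph in some $B_a$.*

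In the proof of the claim, we disregard nowhere dense sets of points $x$. The frontier of $g(X'_a\cap\Gamma)$ has dimension less than $n$. So by definable choice, $(x,H(x))=g(p(x))$ for an $\mathcal S'$-definable $C^1$-map $p$ into $X'_a\cap\Gamma$. We show by induction on $k$ that $p$ maps a neighborhood of $x$ into a regular cell $Y_a$ such that

$$j^kH(g_0(q))=G(a,q)\qquad\text{for all }q\in Y_a\cap\Gamma\text{ near }p(x).\tag{8}$$

Here the family $(Y_a)$ and the map $G$ are $\mathcal S$-definable, and they come from a finite list which is independent of $a$ and $H$.

For $k=0$, take the cells of Lemma 13 and $G=g$. On the manifold $Y_a\cap\Gamma$, the map $g$ has constant rank, which must be $n$. By the rank theorem, it maps a neighborhood of $p(x)$ into the graph of $H$.

For the induction step, refine the cells so that $G(a,\cdot)$ is $C^1$ on them. As $g_0\circ p$ is the identity, $dg_0$ maps $E_{Y_a}(q)$ onto $\mathbb R^n$ for $q$ near $p(x)$. Differentiating (8) along $E_{Y_a}$ therefore determines $j^{k+1}H(g_0(q))$ as an $\mathcal S$-definable function of $(a,q)$. We take $M_k$ to be the closure of the union of the images of the maps $G$. This proves the claim.

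Now fix $k$ and an open box in the domain of $F$. We use the following consequence of Lemma 12. For an $\mathcal S'$-definable family of nowhere dense subsets of boxes of a fixed size, there is $\rho>0$ such that each member misses a subcube of side $\rho$.

Together with cell decomposition, this shows that over some subcube of fixed size, $B_a$ is a union of boundedly many graphs of $C^{k+1}$-functions $H$. They are bounded by a constant $b$. Apply the same fact to the boundaries of the sets $\{|\partial_iH|>r\}$, with $r$ as a further parameter, and then take $r>2b/\rho$. By the mean value theorem, $|\partial_iH|\le r$ on the resulting subcube. Repeating this, we bound all derivatives up to order $k+1$ on a subcube whose size, like the bounds, is independent of $a$.

Along a subsequence of $(a_l)$, these subcubes contain a common open box, and the functions converge there in $C^k$, by the Arzelà–Ascoli theorem. Over this box, $B$ is the union of the graphs of the limit functions. So $F$ agrees with one of them on a smaller box, where $j^kF\in M_k$ by the claim.

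Thus the $\mathcal S'$-definable condition $j^kF(x)\in M_k$ holds on a dense subset of the domain, and hence at its generic points. As $k$ was arbitrary, $J(F,x)$ has rank at most $e$. □

**Corollary 17** *$\mathcal S^*$ is differentially algebraic over $\mathcal S$.*

Proof: The property passes to unions of chains, so it suffices to prove transitivity. Let $\mathcal S_2$ be differentially algebraic over $\mathcal S_1$, and $\mathcal S_1$ over $\mathcal S$. Take $F$ definable in $\mathcal S_2$ and $x$ generic.

Choose among the elements of $J(F,x)$ a finite basis $b(x)$ for definable closure in $\mathcal S_1$. This tuple is generic for $\mathcal S_1$. There is an $\mathcal S_1$-definable map $G$ with

$$\big(x,\,F(x),\,db(x)\big)=G(b(x)).$$

By genericity, this identity holds near $x$. Differentiating it repeatedly, we find that $J(F,x)$ lies in the ring generated by $J(G,b(x))$. The latter set has finite rank over $\mathcal S$. □

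**Proof of Theorem 4:** The Hardy field of $\mathcal S^*$ is an elementary extension of $\mathcal S^*$, in which the germ $x$ of the identity is generic. Let $v$ be its natural valuation, and let $F$ be any germ. By Corollary 17, the germs $x,F,F',\dots$ generate a model $K$ of ${\rm Th}(\mathcal S)$ of finite rank over $\mathbb R$. For polynomially bounded $\mathcal S$, the Wilkie inequality [D2, Section 5] says that this rank bounds the dimension of $vK$ over the field of exponents. So $vK$ has only finitely many archimedean classes.

Suppose that $F$ exceeds all iterated exponentials $\exp_n(x)$. Integration shows that the same holds for $F^\dagger:=F'/F$. The derivative of the bounded germ $1/\log F$ tends to $0$. Therefore,

$$F^\dagger<(\log F)^2<F^{1/n}\qquad\text{for all }n\ge1 .$$

Iterating, we find that $vF,\ vF^\dagger,\ vF^{\dagger\dagger},\dots$ lie in distinct archimedean classes of $vK$. This contradiction proves that $\mathcal S^*$ is exponentially bounded.

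For positive infinite germs $F,G$, applying this to $F\circ G^{-1}$ gives $F\le\exp_n(G)$ for some $n$. So the principal exponential rank of the Hardy field is a singleton. Further, every continuous definable function on $\mathbb R$ is bounded in absolute value by some $\exp_n(|x|)$. Hence a convex subring of a model of $T$ is closed under all these functions, that is, $T$-convex, if and only if it is closed under $\exp$.

Finally, let $\Lambda$ be an ordered set. By compactness, there is a model generated over $\mathbb R$ by positive infinite elements $x_\lambda$, $\lambda\in\Lambda$, such that $\exp_n(x_\lambda)<x_\mu$ for all $n$ and all $\lambda<\mu$. It remains to show that every positive infinite element is equivalent to some $x_\lambda$.

Otherwise, some submodel generated by $r$ of them would have $r+1$ classes. It would then have a strictly increasing chain of $r+2$ $T$-convex subrings. Choose a chain of elementary submodels containing $\mathbb R$, each maximal in the corresponding subring. By [DL, (2.12)], such a maximal submodel maps onto the residue field. So this chain is also strictly increasing. This is impossible in a model of rank at most $r$ over $\mathbb R$. □
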